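\documentclass{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]

\DeclareMathOperator{\tr}{tr}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\vc}[1]{|#1\rangle\!\rangle}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Meas}{\mathcal M}

\title{A dimension-free quantum de Finetti theorem\\ for local measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A quantum system that is correlated in the same way with each of $N$ others can share little entanglement with any one of them. Existing quantitative forms of this principle degrade with the dimension, degrade with the number of measurement settings, or require the settings to be drawn independently. We prove a de Finetti theorem with none of these restrictions: every $N$-extendible state has a single separable approximation that reproduces all local measurements with $k$ outcomes up to error $O(\sqrt{k/N})$. Consequently, any game with a bounded number of answers can be immunized against entanglement by adding a constant number of idle provers, with no change to its questions. The proof rests on a quantum analogue of P\'olya's urn, which doubles the number of systems while moving every average by $O(1/\sqrt N)$. Iterating it yields, for any state, one measurement that estimates all macroscopic observables at the optimal rate.
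\end{abstract}

\section{Introduction}

Entanglement cannot be shared freely. If Alice is correlated in the same way with many Bobs, then whatever she observes together with one of them should have a classical explanation. This principle drives the convergence of semidefinite relaxations for separability, and it is the natural defence of a proof system against entangled provers. When nothing is known about the devices, one would like an error bound that:
\begin{enumerate}[(a)]
\itemsep0em
\item Does not grow with the dimension of the systems;
\item Does not grow with the number of measurements the parties may be asked to perform;
\item Holds for all measurements with one classical model, so that questions may be correlated.
\end{enumerate}
Bounds of this kind are called \textit{quantum de Finetti theorems}, after the infinite versions of St{\o}rmer~\cite{stormer} and Hudson \& Moody~\cite{hudson}. Formally, a state $\rho_{AB}$ is \textit{$N$-extendible} if it is a marginal of a state on $AB_1\cdots B_N$ that is invariant under permutations of the $B_i$. One seeks a \textit{separable} state $\sigma_{AB}$, meaning a mixture of product states, that is close to it.

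Each known approach gives up one of the three properties. In trace norm the error must depend polynomially on the dimension \cite{ckmr,jwx}. Brand\~ao, Christandl \& Yard~\cite{bcy} reduced this to a logarithm for tests with one-way classical communication (see \cite{lismith,fulllocc} for extensions), so (a) still fails. The dimension-free bound of \cite{jwx} is in Hilbert--Schmidt norm, which does not control bounded observables uniformly in the dimension. Terhal, Doherty \& Schwab~\cite{tds} obtain a classical model in any dimension once $N$ reaches the number of Bob's settings (see also \cite{ct}), so (b) fails. The closest work is that of Brand\~ao \& Harrow~\cite{bh}, who achieve (a) and (b) for measurements with $k$ outcomes, with error $O(\sqrt{\log k/N})$, but only on average over \emph{independent} questions. The games that come from the PCP theorem have strongly correlated questions. For such games, generic uses of an extra prover have produced only a soundness gap that is inverse polynomial in the number of questions \cite{kkmtv,ikpsy}.

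This paper shows that (a), (b) and (c) can be had together. We construct a separable $\sigma_{AB}$ such that, for all observables $P$ and $O$ of norm at most one,
\begin{equation}\label{eq:headline}
\big|\tr[(P\otimes O)(\rho_{AB}-\sigma_{AB})]\big|\le \frac{50}{\sqrt N}.
\end{equation}
To our knowledge, no bound tending to zero uniformly in the dimension was previously known for the left side of \eqref{eq:headline}. The technical ingredient is an approximate cloning map whose error decays fast enough for it to be iterated indefinitely.

\textbf{Outline.} Section~\ref{sec:measure} introduces the cloning map and turns it into a measurement. Section~\ref{sec:definetti} derives the de Finetti theorem, and Section~\ref{sec:games} applies it to games. All proofs are in Appendix~\ref{app:proofs}, and Appendix~\ref{app:sharp} treats the sharpness of the rates.

\subsection{Notation, averages and the state-dependent norm}

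All Hilbert spaces are finite-dimensional, an observable is a Hermitian operator, and $[N]:=\{1,\dots,N\}$. A measurement is a finite family of positive operators summing to the identity. We identify it with the channel that outputs its result.

Let $\rho$ be a state on $N$ copies $B_1,\dots,B_N$ of a system $B$. For an observable $O$ on $B$, let $O_i$ be its copy on $B_i$, and define
\[
\bar O_S:=\frac1{|S|}\sum_{i\in S}O_i,\qquad \bar\rho:=\frac1N\sum_{i=1}^N\rho_{B_i},\qquad v(O):=\tr(\bar\rho\,O^2).
\]
We write $\bar O$ for the average over all systems present, and call $\bar\rho$ the \textit{average marginal}. A state is \textit{symmetric} if it is invariant under permutations of the $B_i$.

For an operator $L$ from the space of $\rho$ into any Hilbert space, let
\[
\|L\|_\rho:=\|L\rho^{1/2}\|_2=\big(\tr\rho L^\dagger L\big)^{1/2},
\]
where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. This seminorm equals $\|L\psi\|$ for every purification $\psi$ of $\rho$, and it depends only on the marginal on the systems that $L$ acts on. For an isometry $J$ we have $\|JL\|_\rho=\|L\|_\rho$ and $\|LJ\|_\rho=\|L\|_{J\rho J^\dagger}$.

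\section{Measuring all averages at once}\label{sec:measure}

Averages of different observables commute up to order $1/N$, but in a large dimension there are far more than $N$ of them. Measuring them one after another would destroy the state. Instead, we first manufacture as many systems as we need.

\subsection{A quantum P\'olya urn}

Consider an exchangeable classical sample of size $n$. One can draw $n$ further observations from the predictive distribution given the sample, as in P\'olya's urn \cite{blackwell}. This changes any average by $O(1/\sqrt n)$, and such changes are summable over repeated doublings.

The quantum counterpart of the predictive distribution is the Petz recovery map \cite{petz}. Unlike its classical version, it disturbs the systems it is given. The next result says that averages hardly notice. To state it, we say that an isometry $J:B^{\otimes N}\to B^{\otimes N'}\otimes R$ has \textit{drift} at most $\eta$ at $\rho$ if the output state on $B^{\otimes N'}$ has the same average marginal as $\rho$, and
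\begin{equation}\label{eq:drift}
\|\bar O J-J\bar O\|_\rho\le\eta\sqrt{v(O)}\quad\text{for every observable $O$ on $B$.}
\end{equation}
The first $\bar O$ in \eqref{eq:drift} averages over the $N'$ outputs, and the second over the $N$ inputs. The system $R$ is an environment which is never touched again.

\begin{proposition}[Doubling with small drift]\label{prop:double}
Let $N$ be a multiple of $3$. For every state $\rho$ on $B^{\otimes N}$, there is an isometry $J:B^{\otimes N}\to B^{\otimes 2N}\otimes R$ with drift at most $9/\sqrt N$ at $\rho$.
\end{proposition}

The proof in Appendix~\ref{app:double} shuffles the systems, cuts them into three blocks, and applies to each block the Petz map from one block to two. The third block acts as a witness. It knows the averages of the other two, which forces those averages to nearly commute with the state of the two blocks.

\subsection{One measurement for every observable}

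The output of Proposition~\ref{prop:double} is again a state on copies of $B$, so the proposition applies to it with $2N$ in place of $N$. The drifts form a geometric series. Eventually there are enough systems to give each element of an operator basis its own group.

\begin{theorem}[Joint measurement of all averages]\label{thm:joint}
For every state $\rho$ on $B^{\otimes N}$, there are a measurement $\{E_z\}$ on $B^{\otimes N}$ and real numbers $f_O(z)$, linear in $O$, such that for every observable $O$ on $B$,
\begin{equation}\label{eq:joint}
\Big(\sum_z\big\|E_z^{1/2}\big(\bar O-f_O(z)\big)\big\|_\rho^2\Big)^{1/2}\le32\sqrt{\frac{v(O)}N}.
\end{equation}
\end{theorem}

The proof is in Appendix~\ref{app:joint}. The left side of \eqref{eq:joint} is the root-mean-square error, in the sense of Ozawa~\cite{ozawa}, of reporting $f_O(z)$ in place of measuring $\bar O$. The rate $N^{-1/2}$ is optimal already for qubits (Appendix~\ref{app:sharp}). That unlimited cloning amounts to measurement was shown by Bae \& Ac\'in~\cite{bae} and Chiribella \& D'Ariano~\cite{chiribella}. What we add is a way to reach this limit at bounded total cost: the dimension affects the number of doublings but not the error.

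\subsection{Role of the state}

The measurement in Theorem~\ref{thm:joint} depends on $\rho$, which plays the part of a prior. This cannot be avoided, since a measurement chosen without knowledge of the state or the observable needs a number of copies growing polynomially with the dimension \cite{grier}. Ogata~\cite{ogata} approximates averages by commuting matrices in operator norm, and hence for all states, but with the dimension held fixed.

When $\rho$ is a known mixture of i.i.d.\ states, a natural choice is the pretty good measurement of that mixture \cite{barnum}. This is the tool behind the dimension-free shadow tomography of \cite{jhl,gpstw}. A general symmetric state has no such decomposition, and the urn lets us do without one.

\section{De Finetti theorems}\label{sec:definetti}

\subsection{A separable model for all local measurements}

Suppose now that $\rho$ is a symmetric state on $AB_1\cdots B_N$, where $A$ is arbitrary. We apply Theorem~\ref{thm:joint} to the last $\lceil N/2\rceil$ copies of $B$. Let $p_z$ be the probability of outcome $z$, and let $\rho^z$ be the conditional state of the remaining systems. Define the separable states
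\begin{equation}\label{eq:sigma}
\sigma^{(r)}:=\sum_zp_z\,\rho^z_A\otimes(\rho^z_B)^{\otimes r},
\end{equation}
where $\rho^z_B$ is the marginal of $\rho^z$ on any one unmeasured copy of $B$.

\begin{theorem}[Dimension-free de Finetti theorem]\label{thm:definetti}
Let $N\ge4$ and let $\rho$ be a symmetric state on $AB_1\cdots B_N$. For all observables $P$ on $A$ and $O$ on $B$,
\begin{equation}\label{eq:product}
\big|\tr[(P\otimes O)(\rho_{AB_1}-\sigma^{(1)})]\big|\le\frac{50}{\sqrt N}\,\|P\|_\rho\,\|O_1\|_\rho .
\end{equation}
Moreover, for all $r\in[N]$ and all measurements $\Meas_1,\dots,\Meas_r$ on $B$ with at most $k$ outcomes each,
\begin{equation}\label{eq:multi}
\big\|(\id_A\otimes\Meas_1\otimes\cdots\otimes\Meas_r)(\rho_{AB_1\cdots B_r}-\sigma^{(r)})\big\|_1\le50\,r\sqrt{\frac kN}.
\end{equation}
\end{theorem}

The proof is in Appendix~\ref{app:definetti}. As in \cite{bh}, we condition on a measurement of some of the systems. The difference is that our measurement does not depend on the tests that follow, and this is what gives property~(c). Inequality \eqref{eq:product} implies \eqref{eq:headline}, and it is sharp up to its constant (Appendix~\ref{app:sharp}). With $A$ trivial, \eqref{eq:multi} says that under local measurements a symmetric state looks like one fixed mixture of i.i.d.\ states.

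\subsection{Optimizing over separable states}

For an observable $h$ on $AB$, let $h_{\rm Sep}$ be the maximum of $\tr(h\sigma)$ over separable states. The relaxation of Doherty, Parrilo \& Spedalieri~\cite{dps} replaces separable states by extendible ones.

\begin{corollary}[Convergence at a constant level]\label{cor:sep}
Let $h=\sum_jc_j\,P^{(j)}\otimes O^{(j)}$, where the $c_j$ are real with $\sum_j|c_j|\le1$ and all the observables have norm at most one. For $N\ge4$,
\[
h_{\rm Sep}\le\lambda_{\max}\Big(\frac1N\sum_{i=1}^Nh_{AB_i}\Big)\le h_{\rm Sep}+\frac{50}{\sqrt N}.
\]
\end{corollary}

For such $h$, one eigenvalue computation approximates $h_{\rm Sep}$ to within $\varepsilon$ in time polynomial in $(\dim A)(\dim B)^{O(1/\varepsilon^2)}$. The analysis of \cite{bcy} covers a wider class of tests, but it needs $N$ of order $\log(\dim A)/\varepsilon^2$ and gives quasi-polynomial time.

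\section{Immunizing games against entanglement}\label{sec:games}

In a one-round game $G$, a referee draws questions from an arbitrary joint distribution, sends one to each player, and accepts or rejects their answers. Let $\omega(G)$ be the best acceptance probability for classical players. Let $\omega^*(G)$ be the supremum for players who share a finite-dimensional entangled state. Entanglement can ruin the soundness of a classical proof system \cite{chtw}, which leads to the question: \textit{can one restore soundness, for any game, merely by adding a few provers?}

We use the simplest conceivable transformations, in which the additional provers are asked nothing. If $G$ has two players, let $G_N$ be played by Alice and $N$ Bobs. The referee privately picks one Bob uniformly at random, plays $G$ with him and Alice, and ignores the others. If $G$ has $r$ players, let $G^{[N]}$ be played by $N\ge r$ provers. The referee privately picks $r$ distinct provers in random order, and sends the $i$th of them the index $i$ together with the question of player $i$.

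\begin{theorem}[Monogamy for arbitrary games]\label{thm:games}
Let $N\ge4$. If $G$ has two players and at least one of them has at most $k$ possible answers, then
\[
\omega(G)\le\omega^*(G_N)\le\omega(G)+50\sqrt{k/N}.
\]
If $G$ has $r\le N$ players, each with at most $k$ possible answers, then
\[
\omega(G)\le\omega^*(G^{[N]})\le\omega(G)+25\,r\sqrt{k/N}.
\]
\end{theorem}

The proof is in Appendix~\ref{app:games}. Neither the number of questions nor their distribution appears in the bounds. For instance, in a game where Bob answers with a single bit, $\lceil5000/\varepsilon^2\rceil$ Bobs bring the entangled value within $\varepsilon$ of the classical one.

Hardness results now transfer directly. By the PCP theorem \cite{almss} and parallel repetition \cite{raz}, for every $\varepsilon>0$ there is a $k$ such that it is NP-hard to distinguish $\omega(G)=1$ from $\omega(G)\le\varepsilon/2$, for two-player games with at most $k$ answers. Taking $N=\lceil10^4k/\varepsilon^2\rceil$ in Theorem~\ref{thm:games} gives the following.

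\begin{corollary}[Generic hardness of entangled games]\label{cor:hard}
For every $\varepsilon>0$, it is NP-hard to distinguish $\omega=1$ from $\omega^*\le\varepsilon$ for explicitly given one-round games in which the numbers of provers and answers depend only on $\varepsilon$, and only two provers are questioned.
\end{corollary}

The power of entangled proof systems is known by other means, and in much stronger forms \cite{iv,mipre}. Those proofs rebuild the protocol around a multilinearity or low-degree test that is sound against entanglement. Here the game is a black box and the honest provers keep their classical strategy.

Theorem~\ref{thm:games} is specific to quantum mechanics. There are systems of three-variable parity equations in $n$ variables of which only about half can be satisfied, and which nevertheless admit consistent distributions of local solutions on all sets of $\Omega(n)$ variables \cite{grigoriev,schoenebeck}. In the game where Alice is sent an equation and Bob one of its variables, these distributions form a no-signalling strategy that always wins $G_N$, for $N$ as large as $\Omega(n)$. The bound of \cite{bh} for independent questions holds for all no-signalling strategies, so no argument at that level of generality can give (c).

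\section{Summary}

We proved that an $N$-extendible state has one separable model for all local measurements with few outcomes, with an error that depends on neither the dimension nor the number of settings. It follows that a constant number of idle provers immunizes any game with a bounded number of answers. Both results come from doubling the number of systems repeatedly with the Petz map, which gives a single measurement for all averages.

Some quantitative questions remain. Our dependence on the number of outcomes is $\sqrt k$, whereas \cite{bh} achieves $\sqrt{\log k}$ for independent questions. The rate $N^{-1/2}$ is optimal in \eqref{eq:joint} and \eqref{eq:product}, but we have not shown it to be optimal in \eqref{eq:headline} or in Theorem~\ref{thm:games}. Finally, our constant number of provers is large, and we do not address what three provers can achieve.

\begin{thebibliography}{99}
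\small
\itemsep0em
\bibitem{stormer} E.~St{\o}rmer. Symmetric states of infinite tensor products of $C^*$-algebras. \textit{J. Funct. Anal.}, 3, 1969.
\bibitem{hudson} R.~L. Hudson and G.~R. Moody. Locally normal symmetric states and an analogue of de Finetti's theorem. \textit{Z. Wahrsch. Verw. Gebiete}, 33, 1976.
\bibitem{ckmr} M.~Christandl, R.~K\"onig, G.~Mitchison, and R.~Renner. One-and-a-half quantum de Finetti theorems. \textit{Commun. Math. Phys.}, 273, 2007.
\bibitem{jwx} F.~G. Jeronimo, P.~Wu, and H.~Xu. Optimal quantum de Finetti theorems via argmax rounding. arXiv:2608.02590, 2026.
\bibitem{bcy} F.~G. S.~L. Brand\~ao, M.~Christandl, and J.~Yard. Faithful squashed entanglement. \textit{Commun. Math. Phys.}, 306, 2011.
\bibitem{lismith} K.~Li and G.~Smith. Quantum de Finetti theorem under fully-one-way adaptive measurements. \textit{Phys. Rev. Lett.}, 114, 2015.
\bibitem{fulllocc} A quantum de Finetti theorem for full LOCC. arXiv:2612.22902, 2026.
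\bibitem{tds} B.~M. Terhal, A.~C. Doherty, and D.~Schwab. Symmetric extensions of quantum states and local hidden variable theories. \textit{Phys. Rev. Lett.}, 90, 2003.
\bibitem{ct} M.~Christandl and B.~Toner. Finite de Finetti theorem for conditional probability distributions describing physical theories. \textit{J. Math. Phys.}, 50, 2009.
\bibitem{bh} F.~G. S.~L. Brand\~ao and A.~W. Harrow. Quantum de Finetti theorems under local measurements with applications. \textit{Commun. Math. Phys.}, 353, 2017. arXiv:1210.6367.
\bibitem{kkmtv} J.~Kempe, H.~Kobayashi, K.~Matsumoto, B.~Toner, and T.~Vidick. Entangled games are hard to approximate. \textit{SIAM J. Comput.}, 40, 2011.
\bibitem{ikpsy} T.~Ito, H.~Kobayashi, D.~Preda, X.~Sun, and A.~C.-C. Yao. Generalized Tsirelson inequalities, commuting-operator provers, and multi-prover interactive proof systems. In \textit{CCC}, 2008.
\bibitem{blackwell} D.~Blackwell and J.~B. MacQueen. Ferguson distributions via P\'olya urn schemes. \textit{Ann. Statist.}, 1, 1973.
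\bibitem{petz} D.~Petz. Sufficiency of channels over von Neumann algebras. \textit{Quart. J. Math.}, 39, 1988.
\bibitem{ozawa} M.~Ozawa. Uncertainty relations for joint measurements of noncommuting observables. \textit{Phys. Lett. A}, 320, 2004.
\bibitem{bae} J.~Bae and A.~Ac\'in. Asymptotic quantum cloning is state estimation. \textit{Phys. Rev. Lett.}, 97, 2006.
\bibitem{chiribella} G.~Chiribella and G.~M. D'Ariano. Quantum information becomes classical when distributed to many users. \textit{Phys. Rev. Lett.}, 97, 2006.
\bibitem{grier} D.~Grier, H.~Pashayan, and L.~Schaeffer. Sample-optimal classical shadows for pure states. \textit{Quantum}, 8, 2024.
\bibitem{ogata} Y.~Ogata. Approximating macroscopic observables in quantum spin systems with commuting matrices. \textit{J. Funct. Anal.}, 264, 2013.
\bibitem{barnum} H.~Barnum and E.~Knill. Reversing quantum dynamics with near-optimal quantum and classical fidelity. \textit{J. Math. Phys.}, 43, 2002.
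\bibitem{jhl} F.~G. Jeronimo, Q.~Huang, and L.~Liu. Dimension-free polylogarithmic quantum shadow tomography. arXiv:2608.06345, 2026.
\bibitem{gpstw} S.~Grewal, A.~Pelecanos, J.~Spilecki, E.~Tang, and J.~Wright. Pretty good shadow tomography. arXiv:2610.06781, 2026.
\bibitem{dps} A.~C. Doherty, P.~A. Parrilo, and F.~M. Spedalieri. Complete family of separability criteria. \textit{Phys. Rev. A}, 69, 2004.
\bibitem{chtw} R.~Cleve, P.~H{\o}yer, B.~Toner, and J.~Watrous. Consequences and limits of nonlocal strategies. In \textit{CCC}, 2004.
\bibitem{almss} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy. Proof verification and the hardness of approximation problems. \textit{J. ACM}, 45, 1998.
\bibitem{raz} R.~Raz. A parallel repetition theorem. \textit{SIAM J. Comput.}, 27, 1998.
\bibitem{iv} T.~Ito and T.~Vidick. A multi-prover interactive proof for NEXP sound against entangled provers. In \textit{FOCS}, 2012.
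\bibitem{mipre} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright, and H.~Yuen. $\mathrm{MIP}^*=\mathrm{RE}$. arXiv:2001.04383, 2020.
\bibitem{grigoriev} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \textit{Theoret. Comput. Sci.}, 259, 2001.
\bibitem{schoenebeck} G.~Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. In \textit{FOCS}, 2008.
\bibitem{wy} E.~P. Wigner and M.~M. Yanase. Information contents of distributions. \textit{Proc. Natl. Acad. Sci. USA}, 49, 1963.
\bibitem{vidick} T.~Vidick. Almost synchronous quantum correlations. \textit{J. Math. Phys.}, 63, 2022.
\end{thebibliography}

\newpage
\appendix

\section{Proofs of the main results}\label{app:proofs}

\subsection{Preliminary facts}

The first lemma is the classical variance formula for sampling without replacement.

\begin{lemma}[Disjoint samples agree]\label{lem:sample}
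Let $\rho$ be a symmetric state on $B^{\otimes N}$, and let $S,T\subset[N]$ be disjoint and nonempty. For every observable $O$,
\[
\|\bar O_S-\bar O_T\|_\rho^2\le\frac N{N-1}\Big(\frac1{|S|}+\frac1{|T|}\Big)v(O).
\]
\end{lemma}

\begin{proof}
Let $v=v(O)$ and $\kappa=\tr(\rho\,O_1O_2)$. For real $a_1,\dots,a_N$, symmetry gives
\[
\Big\|\sum_ia_iO_i\Big\|_\rho^2=(v-\kappa)\sum_ia_i^2+\kappa\Big(\sum_ia_i\Big)^2.
\]
Taking every $a_i=1$ shows that $\kappa\ge-v/(N-1)$. The coefficients of $\bar O_S-\bar O_T$ sum to zero, and their squares sum to $1/|S|+1/|T|$.
\end{proof}

The second lemma bounds the Wigner--Yanase skew information \cite{wy} of an observable that can be predicted from another system. Estimates of this type are standard in the study of almost synchronous strategies (see \cite{vidick}). We include a proof.

\begin{lemma}[Predictable observables nearly commute with the state]\label{lem:skew}
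Let $\rho$ be a state on $CD$, and let $Y$ and $Y'$ be observables on $C$ and $D$, respectively. Then
\[
\big\|[Y,\rho_C^{1/2}]\big\|_2\le\sqrt2\,\|Y-Y'\|_\rho.
\]
\end{lemma}

\begin{proof}
After enlarging $D$, we may assume that $\rho$ is the pure state $\psi=\sum_is_i\ket i\ket i$. Here the $\ket i$ run over a full eigenbasis of $\rho_C$ and an orthonormal family in $D$, and $s_i\ge0$. The coefficient of $\ket i\ket j$ in $(Y-Y')\psi$ is $e_{ij}=s_jY_{ij}-s_iY'_{ji}$. Since $Y$ and $Y'$ are Hermitian, $\overline{e_{ji}}=s_iY_{ij}-s_jY'_{ji}$, and hence
\[
s_je_{ij}-s_i\overline{e_{ji}}=(s_j^2-s_i^2)Y_{ij}.
\]
Dividing by $s_i+s_j$ gives $|s_j-s_i|\,|Y_{ij}|\le\max(|e_{ij}|,|e_{ji}|)$, which is also true when $s_i=s_j=0$. The left side is the modulus of the $(i,j)$ entry of $[Y,\rho_C^{1/2}]$. Square and sum over $i$ and $j$.
\end{proof}

We will also use two properties of drift.

\paragraph{Drifts add.} Suppose that $J_1$ has drift at most $\eta_1$ at $\rho$, and that $J_2$ has drift at most $\eta_2$ at the output of $J_1$. The form $v$ is the same before and after $J_1$, and
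\[
\bar OJ_2J_1-J_2J_1\bar O=(\bar OJ_2-J_2\bar O)J_1+J_2(\bar OJ_1-J_1\bar O).
\]
Thus $J_2J_1$ has drift at most $\eta_1+\eta_2$ at $\rho$.

\paragraph{Shuffling is free.} Let $U_\pi$ permute the $N$ systems according to $\pi$. The \textit{shuffle} is the isometry $(N!)^{-1/2}\sum_\pi U_\pi\otimes\ket\pi$, with $\ket\pi$ placed in the environment. Its output is symmetric and has the same average marginal as its input. Every $U_\pi$ commutes with $\bar O$, so its drift is zero.

\subsection{Proof of Proposition~\ref{prop:double}}\label{app:double}

By shuffling first, we may assume that $\rho$ is symmetric. Write $N=3n$ and split $[N]$ into blocks $S,T,U$ of size $n$. We construct an isometry from one block to two, bound its error, and then apply it to all three blocks.

\paragraph{Step 1.} Fix a basis of $B$, and give each block a mirror copy, marked by a tilde. For an operator $K$ on a union of blocks, put $\vc K:=\sum_{a,b}K_{ab}\ket a\ket b$ in the product basis, with $\ket b$ in the mirror copies. The norm of $\vc K$ is $\|K\|_2$, and
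\[
(L\otimes I)\vc K=\vc{LK},\qquad(I\otimes L^{\mathsf T})\vc K=\vc{KL}.
\]
Consider the unit vectors $\phi:=\vc{\rho_S^{1/2}}$ on $S\tilde S$ and $\phi':=\vc{\rho_{ST}^{1/2}}$ on $ST\tilde S\tilde T$. They purify $\rho_S$ and $\rho_{ST}$, and both have the marginal $\rho_S^{\mathsf T}$ on $\tilde S$. Purifications of the same state differ by an isometry on the purifying system. So there is an isometry
\[
V:S\to ST\tilde T\quad\text{with}\quad V\phi=\phi'.
\]
(On the support of $\rho_S$, it is a dilation of the Petz map of the partial trace over $T$.) We regard $\tilde T$ as its environment, so that $V$ maps $\rho_S$ to $\rho_{ST}$.

\paragraph{Step 2.} Fix an observable $O$ and write $v=v(O)$. Since $V$ does not act on $\tilde S$, it commutes with the operator $\bar O_S^{\mathsf T}$ on $\tilde S$. Applying that operator to both sides of $V\phi=\phi'$ gives
\[
V\vc{\rho_S^{1/2}\bar O_S}=\vc{\rho_{ST}^{1/2}\bar O_S}.
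\]
It follows that
\begin{equation}\label{eq:three}
(\bar O_{ST}V-V\bar O_S)\phi=\vc{[\bar O_{ST},\rho_{ST}^{1/2}]}+\vc{\rho_{ST}^{1/2}(\bar O_{ST}-\bar O_S)}-V\vc{[\bar O_S,\rho_S^{1/2}]}.
\end{equation}
We bound the three terms using Lemmas~\ref{lem:sample} and~\ref{lem:skew}, together with $N/(N-1)\le3/2$:
\begin{align*}
\big\|[\bar O_{ST},\rho_{ST}^{1/2}]\big\|_2^2&\le2\,\|\bar O_{ST}-\bar O_U\|_\rho^2\le\frac{9v}{2n},\\
\big\|\rho_{ST}^{1/2}(\bar O_{ST}-\bar O_S)\big\|_2^2&=\tfrac14\,\|\bar O_T-\bar O_S\|_\rho^2\le\frac{3v}{4n},\\
\big\|[\bar O_S,\rho_S^{1/2}]\big\|_2^2&\le2\,\|\bar O_S-\bar O_{TU}\|_\rho^2\le\frac{9v}{2n}.
\end{align*}
Since $\phi$ purifies $\rho_S$ and $n=N/3$, identity \eqref{eq:three} yields
\begin{equation}\label{eq:block}
\|\bar O_{ST}V-V\bar O_S\|_{\rho_S}\le\Big(2\sqrt{\tfrac{27}2}+\tfrac32\Big)\sqrt{\frac vN}\le9\sqrt{\frac vN}.
\end{equation}

\paragraph{Step 3.} Let $J:=V\otimes V\otimes V$, with one factor acting on each of $S$, $T$ and $U$. It has $6n=2N$ output systems. Each input block has marginal $\rho_S$, so its output has marginal $\rho_{ST}$, and the average marginal is preserved. Writing $\Delta:=\bar O_{ST}V-V\bar O_S$, we have
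\[
\bar OJ-J\bar O=\tfrac13\big(\Delta\otimes V\otimes V+V\otimes\Delta\otimes V+V\otimes V\otimes\Delta\big).
\]
Because $V^\dagger V=I$, each of the three tensor products has $\rho$-norm $\|\Delta\|_{\rho_S}$. By \eqref{eq:block}, the drift of $J$ is at most $9/\sqrt N$. \qed

\subsection{Proof of Theorem~\ref{thm:joint}}\label{app:joint}

If $\dim B=1$, every observable is a scalar and there is nothing to prove. If $N\le1024$, use the trivial measurement and $f_O=0$, since $\|\bar O\|_\rho^2\le\frac1N\sum_i\|O_i\|_\rho^2=v(O)$. So assume $N>1024$ and $D:=(\dim B)^2\ge4$, and set $s:=4DN$.

\paragraph{Step 1.} Shuffle, and then move all but the first $N_0:=3\lfloor N/3\rfloor$ systems to the environment. If any systems are moved, the averages before and after differ by $\frac{N-N_0}N(\bar O_{[N]\setminus[N_0]}-\bar O_{[N_0]})$. In a symmetric state each of these two averages has norm at most $\sqrt{v(O)}$, so this step has drift at most $4/N$.

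Next, apply Proposition~\ref{prop:double} repeatedly, each time to the current state, until there are $M\ge Ds$ systems. Shuffle once more. The composite isometry $J$ has drift at most
\begin{equation}\label{eq:total}
\frac4N+\sum_{t\ge0}\frac9{\sqrt{2^tN_0}}=\frac4N+\frac9{(1-2^{-1/2})\sqrt{N_0}}\le\frac{31}{\sqrt N},
\end{equation}
where we used $N>1024$ and $N_0\ge N-2$. Its output $\rho'$ is a symmetric state on $B^{\otimes M}$ with average marginal $\bar\rho$.

\paragraph{Step 2.} The observables on $B$ form a real vector space of dimension $D$, on which $v$ is a positive semidefinite quadratic form. Choose a basis $H^1,\dots,H^D$ that diagonalizes $v$, and disjoint sets $S_1,\dots,S_D\subset[M]$ of size $s$. For $O=\sum_ao_aH^a$, define
\[
F_O:=\sum_ao_a\,\bar H^a_{S_a}.
\]
We have $\bar H^a_{S_a}-\bar H^a=(1-s/M)(\bar H^a_{S_a}-\bar H^a_{[M]\setminus S_a})$, and Lemma~\ref{lem:sample} bounds its $\rho'$-norm by $2\sqrt{v(H^a)/s}$. Since $v(O)=\sum_ao_a^2v(H^a)$, the Cauchy--Schwarz inequality gives
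\[
\|F_O-\bar O\|_{\rho'}\le\frac2{\sqrt s}\sum_a|o_a|\sqrt{v(H^a)}\le2\sqrt{\frac{D\,v(O)}s}=\sqrt{\frac{v(O)}N}.
\]
Combining this with \eqref{eq:total}, we get $\|F_OJ-J\bar O\|_\rho\le32\sqrt{v(O)/N}$.

\paragraph{Step 3.} The operators $\bar H^a_{S_a}$ act on disjoint systems, so they have joint spectral projections $\Pi_z$. Thus $F_O=\sum_zf_O(z)\Pi_z$ with $f_O(z)$ real and linear in $O$. The operators $E_z:=J^\dagger\Pi_zJ$ form a measurement on the original systems, and
\[
\sum_z\big\|E_z^{1/2}(f_O(z)-\bar O)\big\|_\rho^2=\sum_z\big\|\Pi_z(F_OJ-J\bar O)\big\|_\rho^2=\|F_OJ-J\bar O\|_\rho^2.
\]
Together with Step 2, this proves \eqref{eq:joint}. \qed

\subsection{Proofs of Theorem~\ref{thm:definetti} and Corollary~\ref{cor:sep}}\label{app:definetti}

Let $U$ be the set of the last $\lceil N/2\rceil$ indices, and let $\{E_z\}$ and $f_O$ be given by Theorem~\ref{thm:joint} for the state $\rho_U$. Outcomes with $p_z=0$ are omitted. Each $\rho^z$ is symmetric in the unmeasured copies of $B$. Write $m_O(z):=\tr(\rho^z_BO)$.

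\paragraph{Step 1.} We first show that averages have small conditional variance. Let $W\subset[N]\setminus U$ have at least $N/4$ elements. Under $\rho^z$ the observable $\bar O_W$ has mean $m_O(z)$, and the mean minimizes the mean squared deviation. Hence
\begin{align}
\Big(\sum_zp_z\|\bar O_W-m_O(z)\|_{\rho^z}^2\Big)^{1/2}
&\le\Big(\sum_z\big\|E_z^{1/2}(\bar O_W-f_O(z))\big\|_\rho^2\Big)^{1/2}\notag\\
&\le\|\bar O_W-\bar O_U\|_\rho+32\sqrt{v(O)/|U|}\notag\\
&\le(\sqrt8+32\sqrt2)\sqrt{v(O)/N}\ \le\ 50\sqrt{v(O)/N}.\label{eq:var}
\end{align}
The second line uses the triangle inequality, the identity $\sum_z\|E_z^{1/2}L\|_\rho^2=\|L\|_\rho^2$, and \eqref{eq:joint}. The third uses Lemma~\ref{lem:sample} with $N/(N-1)\le4/3$.

\paragraph{Step 2.} Fix $1\le i\le N/4$. For each $z$, let $T_z$ be an observable on $AB_1\cdots B_{i-1}$. The set $W=\{i,\dots,\lfloor N/2\rfloor\}$ has at least $N/4$ elements. By symmetry, replacing $O_i$ with $\bar O_W$ does not change $\tr[\rho^z\,T_z\otimes O_i]$. The Cauchy--Schwarz inequality and \eqref{eq:var} therefore give
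\begin{equation}\label{eq:cov}
\Big|\sum_zp_z\tr\big[\rho^z\,T_z\otimes(O_i-m_O(z))\big]\Big|\le50\sqrt{\frac{v(O)}N}\,\Big(\sum_zp_z\|T_z\|_{\rho^z}^2\Big)^{1/2}.
\end{equation}
Taking $i=1$ and $T_z=P$ proves \eqref{eq:product}.

\paragraph{Step 3.} If $r>N/4$, the right side of \eqref{eq:multi} exceeds $2$ and the claim is trivial. Otherwise, define
\[
\Gamma_i^z:=\rho^z_{AB_1\cdots B_i}-\rho^z_{AB_1\cdots B_{i-1}}\otimes\rho^z_B,\quad\text{so that}\quad
\rho_{AB_1\cdots B_r}-\sigma^{(r)}=\sum_{i=1}^r\sum_zp_z\,\Gamma_i^z\otimes(\rho_B^z)^{\otimes(r-i)}.
\]
Let $\{Q^{i,b}\}_b$ be the elements of $\Meas_i$. The other measurements can only decrease the trace norm of the $i$th term, so the left side of \eqref{eq:multi} is at most
\[
\sum_{i=1}^r\sum_b\sum_zp_z\big\|\tr_{B_i}[\Gamma_i^z\,Q^{i,b}_i]\big\|_1.
\]
Each of these trace norms equals $\tr[\rho^z\,T_z\otimes(Q^{i,b}_i-m_{Q^{i,b}}(z))]$ for some observable $T_z$ of norm at most one. By \eqref{eq:cov}, the sum over $z$ is at most $50\sqrt{v(Q^{i,b})/N}$. Finally, $\sum_bv(Q^{i,b})\le\sum_b\tr(\bar\rho\,Q^{i,b})=1$, so $\sum_b\sqrt{v(Q^{i,b})}\le\sqrt k$. This proves \eqref{eq:multi}. \qed

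\begin{proof}[Proof of Corollary~\ref{cor:sep}]
The lower bound follows by testing on states $\alpha_A\otimes\beta^{\otimes N}$. For the upper bound, average a top eigenstate over permutations to obtain a symmetric $\rho$ with $\tr(h\rho_{AB_1})=\lambda_{\max}$. Then apply \eqref{eq:product} to each term of $h$, with the same $\sigma^{(1)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:games}}\label{app:games}

For the lower bounds, every prover follows an optimal deterministic strategy for $G$ in the role assigned to him.

\paragraph{Step 1.} Consider a strategy for $G_N$ with a state on $AC_1\cdots C_N$. Put $B:=C_1\oplus\cdots\oplus C_N$, and embed each $C_i$ in the $i$th copy of $B$. Let $\rho$ be the resulting state, averaged over permutations of the copies. For each question to Bob, measure $B$ with the direct sum of the $N$ Bobs' measurements. Then $\rho_{AB_1}$, with these measurements and those of Alice, wins $G$ with exactly the probability with which the original strategy wins $G_N$.

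\paragraph{Step 2.} Suppose that Alice has at most $k$ answers. For a fixed pair of questions, the acceptance operator has the form $\sum_aP^a\otimes O^a$, where $\{P^a\}$ is her measurement and $0\le O^a\le I$. By \eqref{eq:product}, replacing $\rho_{AB_1}$ with $\sigma^{(1)}$ changes its expectation by at most
\[
\frac{50}{\sqrt N}\sum_a\|P^a\|_\rho\le\frac{50}{\sqrt N}\sum_a\sqrt{\tr(\rho_AP^a)}\le50\sqrt{\frac kN}.
\]
If instead Bob has at most $k$ answers, expand the acceptance operator over his answers and argue in the same way. The state $\sigma^{(1)}$ is the same for all questions. Measuring it is a classical strategy with shared randomness $z$, so it wins $G$ with probability at most $\omega(G)$.

\paragraph{Step 3.} For $G^{[N]}$, symmetrize as in Step 1, with $A$ trivial. The marginal $\rho_{B_1\cdots B_r}$ is the average of the states of all ordered $r$-tuples of distinct provers. By \eqref{eq:multi}, for each tuple of questions, replacing it with $\sigma^{(r)}$ changes the distribution of the answers by at most $25r\sqrt{k/N}$ in total variation. Measuring $\sigma^{(r)}$ is again a classical strategy for $G$. \qed

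\section{Sharpness of the rates}\label{app:sharp}

In this appendix $A$ and $B$ are qubits, and $X,Y$ are the Pauli matrices.

\paragraph{Joint measurement.} We use the argument behind Ozawa's uncertainty relation \cite{ozawa}. Let $\rho$ be the pure state $\psi=\ket0^{\otimes N}$, so that $v(X)=v(Y)=1$. Suppose that some measurement makes the left side of \eqref{eq:joint} at most $\eta$ for both $X$ and $Y$. Put $J:=\sum_zE_z^{1/2}\otimes\ket z$ and $F_O:=\sum_zf_O(z)\ket z\bra z$.

The vectors $J\bar X\psi$ and $J\bar Y\psi$ have norm $N^{-1/2}$, and their inner product has imaginary part $1/N$. They lie within $\eta$ of $F_XJ\psi$ and $F_YJ\psi$, whose inner product is real. Hence $1/N\le2\eta/\sqrt N+\eta^2$, and so $\eta\ge(\sqrt2-1)/\sqrt N$.

\paragraph{Separable approximation.} Let $\ket w$ be the uniform superposition of the $N$ strings of weight one, and let $\rho$ be the pure state $(\ket0_A\ket0^{\otimes N}+\ket1_A\ket w)/\sqrt2$. Its marginal on $AB_1$ has entries $\rho_{00,11}=1/(2\sqrt N)$ and $\rho_{01,01}=0$.

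Suppose that a separable $\sigma$ satisfies \eqref{eq:product} with some $\eta\le1/(2\sqrt N)$ in place of $50/\sqrt N$. Testing with $X\otimes X$ and $Y\otimes Y$, and then with $\ket0\bra0\otimes\ket1\bra1$, gives
\[
\operatorname{Re}\sigma_{00,11}\ge\frac1{2\sqrt N}-\frac\eta2\ge\frac1{4\sqrt N},\qquad\sigma_{01,01}\le\frac\eta{2\sqrt N}.
\]
Pure product states satisfy $|\sigma_{00,11}|^2=\sigma_{01,01}\,\sigma_{10,10}$. By the Cauchy--Schwarz inequality, separable states therefore satisfy $|\sigma_{00,11}|^2\le\sigma_{01,01}$. It follows that $\eta\ge1/(8\sqrt N)$.

\end{document}
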